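\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{chngcntr}
\usepackage[colorlinks=true]{hyperref}

\counterwithin{equation}{subsection}
\counterwithout{subsection}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcounter{intro}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{intro-problem}[intro]{Problem}
\newtheorem{intro-theorem}[intro]{Theorem}
\newtheorem{intro-corollary}[intro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem*{notation}{Notation}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
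\newcommand{\jj}{\mathfrak{j}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\length}{length}

\begin{document}

\title{On the Betti numbers of minimal threefolds of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Euler number of a smooth threefold with ample canonical class is bounded linearly by the canonical volume. We treat the remaining case of this problem in the geography of threefolds, where the canonical class is only nef and big. We prove that all Betti numbers are then bounded by a constant times the square of the volume. The exponent is optimal, both for the Picard number and for the Euler number. The main step is a sharp bound for the number of crepant divisors over a Gorenstein canonical model.
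\end{abstract}

\maketitle

\section{Introduction}

This paper determines how fast the total Betti number and the Euler number of a smooth minimal threefold of general type can grow with its canonical volume. We work over $\CC$.

For a minimal surface of general type, the inequalities of Noether and of Bogomolov--Miyaoka--Yau confine $c_2/c_1^2$ to a bounded interval. Hunt \cite{Hun89} began the corresponding study in dimension three, and asked whether the ratios of the Chern numbers remain bounded; see also the introduction of \cite{DS17}. Let $Y$ be a smooth projective threefold with $K_Y$ nef and big. The number $c_1c_2$ is comparable to $c_1^3=-K_Y^3$ by \cite{Miy87} and \cite{CH06}, so the question concerns the topological Euler number $c_3$.

\begin{intro-problem}\label{problem}
Let $Y$ be a smooth minimal threefold of general type. Is $c_3(Y)/K_Y^3$ bounded? If not, what is the optimal order of a bound for $|c_3(Y)|$ in terms of $K_Y^3$?
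\end{intro-problem}

The answer is known when $K_Y$ is ample. In that case Chang, Kim and Nollet \cite{CKN98} gave a quadratic bound, Chang and Lopez \cite{CL01} improved it to a linear one, and Du and Sun \cite{DS17} obtained linear bounds for all Chern numbers in all dimensions. When $K_Y$ is only nef, the pluricanonical maps contract part of $Y$, and the topology of that part has to be controlled by other means. The boundedness of minimal models, proved by Martinelli, Schreieder and Tasin \cite{MST20}, shows that $c_3(Y)$ is bounded by some function of $K_Y^3$, but gives no rate of growth. As far as we know, no polynomial bound was available. See \cite{Mul26} for a recent discussion of the higher Chern numbers of minimal varieties.

\begin{intro-theorem}\label{main}
There is an absolute constant $C$ such that every smooth projective threefold $Y$ with $K_Y$ nef and big satisfies
$$\sum_i b_i(Y)\leq C\,(K_Y^3)^2.$$
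\end{intro-theorem}

The exponent cannot be lowered. The classical fiber product construction (compare \cite{Sch88}) gives, for every $N\geq 2$, a smooth minimal threefold $Y_N$ with
$$K_{Y_N}^3=216N-192,\qquad c_3(Y_N)=2N^2-216N+32,\qquad \rho(Y_N)\geq N^2;$$
see Example \ref{example}. Together with Theorem \ref{main}, this solves Problem \ref{problem}.

\begin{intro-corollary}\label{cor}
There are constants $c,C>0$ with the following property. For all large $V$, the maximum of $|c_3(Y)|$ over the smooth minimal threefolds of general type with $K_Y^3\leq V$ lies between $cV^2$ and $CV^2$. The same holds for the Picard number and for the total Betti number.
\end{intro-corollary}

The quadratic growth comes from divisors that are contracted to points of the canonical model. We deduce Theorem \ref{main} from the following statement, in which no crepant resolution is assumed to exist. Here $q(E)$ is the irregularity of a smooth projective model of $E$.

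\begin{intro-theorem}\label{crepant}
There is an absolute constant $C$ such that every projective threefold $X$ with Gorenstein canonical singularities and $K_X$ ample satisfies
$$\sum_E\big(1+q(E)\big)\leq C\,(K_X^3)^2,$$
where $E$ runs over the exceptional divisors over $X$ of discrepancy $0$.
\end{intro-theorem}

The proof uses a general projection of $X$ to a plane. Roughly speaking, the crepant divisors lie over linearly many valuations of the plane, and there are linearly many over each of them. Both counts rest on one fact: a curve in $X$ can have high contact with a crepant divisor only if it has large degree (Proposition \ref{contact}).

We do not compute the constants. We also do not decide whether $b_3(Y)$, and hence $-c_3(Y)$, satisfies a linear bound.

\section{Preliminaries}

\subsection{Crepant divisors}\label{conventions}
In this section we fix the conventions used throughout.

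\begin{notation}
From now on $X$ is a projective threefold with Gorenstein canonical singularities, $K=K_X$ is ample, and $V=K^3\geq1$. We write $a\lesssim b$ if $a\leq Cb$ for an absolute constant $C$.

A \emph{crepant valuation} is the valuation $v=\ord_E$ of an exceptional divisor over $X$ of discrepancy $0$. We write $E_v$ for a smooth projective model of $E$. There are finitely many crepant valuations, since each appears on every resolution. Let $P$ be the set of closed points that are centers of crepant valuations, and let $\Sigma$ be the union of the curves in $\Sing X$. At a general point of $\Sigma$, the transversal singularity of $X$ is Du Val.
\end{notation}

By \cite[Theorem 1.1 and Lemma 1.2]{Kol93}, a bounded multiple of $K$ is very ample. Kodaira vanishing and Castelnuovo--Mumford regularity then give an absolute integer $m$ such that $kK$ is very ample for all $k\geq m$. We embed $X$ by $H=mK$, and measure degrees with $H$. A section has \emph{bounded degree} if it is a section of $\OO_X(kK)$ with $k\lesssim 1$.

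Fix a general form $\Omega\in H^0(X,mK)$. For a valuation $v=c\cdot\ord_F$ of a finite extension of $\CC(X)$, with $F$ a prime divisor on a smooth model, put
$$A_\Omega(v)=c\Big(1+\frac1m\ord_F\Omega\Big).$$
By the Hurwitz formula, $A_\Omega(v)$ does not change when $v$ is extended to a finite extension. It equals $1$ for crepant valuations.

Since $X$ is canonical, $\Omega$ is regular on any normal Gorenstein model $W$ of such an extension. So if $v$ has a center on $W$, and $A_W$ denotes the log discrepancy, then
\begin{equation}\label{logorder}
A_\Omega(v)\geq A_W(v).
\end{equation}

\subsection{Background results}
We collect here the general results on which the argument relies.

\subsubsection{} We use B\'ezout's theorem in the following form \cite[\S12.3]{Ful98}. Let $L$ be very ample on a projective variety of dimension $n$, and let $D_1,\dots,D_j\in|L|$. Then the sum of the $L$-degrees of the irreducible components of $D_1\cap\dots\cap D_j$ is at most $L^n$.

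\subsubsection{} The next statement follows from Nadel vanishing on $X$ and Castelnuovo--Mumford regularity; see \cite[\S9.4]{Laz04}.

\begin{lemma}\label{nadel}
Let $\mathfrak a\neq0$ be an ideal such that $\mathfrak a\otimes\OO_X(kK)$ is globally generated, and let $0<c\leq 1$ be rational. Then the multiplier ideal $\mathcal J(\mathfrak a^c)$ becomes globally generated after twisting by $(k+3m+2)K$.
\end{lemma}

By the definition of the multiplier ideal, $v(\mathcal J(\mathfrak a^c))\geq\lfloor c\,v(\mathfrak a)\rfloor$ for every crepant $v$.

\subsubsection{} The boundedness of complements enters only through the following lemma.

\begin{lemma}\label{mult}
There is an absolute integer $M$ such that $v(\mm_x)\leq M$ for every crepant valuation $v$ with center $x\in P$.
\end{lemma}

\begin{proof}
By \cite[Lemma 1]{Xu14} there is a projective birational morphism $g\colon X'\to X$ such that $F=g^{-1}(x)$ is a prime divisor, $(X',F)$ is plt, and $-(K_{X'}+F)$ is $g$-ample. By \cite[Theorem 1.8]{Bir19} there are an absolute integer $M$ and a boundary $B^+\geq F$ such that, over a neighborhood of $x$, the pair $(X',B^+)$ is log canonical and $M(K_{X'}+B^+)\sim0$.

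Put $B=g_*B^+$. The pair $(X,B)$ is log canonical and not klt at $x$. As $K$ is Cartier, $MB$ is an effective Cartier divisor through $x$. Hence $v(\mm_x)\leq v(MB)\leq M$.
\end{proof}

\subsubsection{} Finally, we need stable reduction over a base of dimension two.

\begin{theorem}[\cite{dJO97}]\label{djo}
Let $B$ be a smooth variety and $D\subset B$ a normal crossings divisor. If a smooth projective family of curves of genus at least $2$ over $B\setminus D$ extends to a stable family over the generic points of $D$, then it extends to a stable family over $B$.
\end{theorem}

\section{First results}

\subsection{The Jacobian ideal}
In this section we construct sections of bounded degree that vanish to high order along crepant divisors.

Define the ideal $\jj\subseteq\OO_X$ by requiring that $\jj\cdot\omega_X$ be the image of $\Omega_X^3\to\omega_X$. On projective space the sheaf $\Omega^3(4)$ is globally generated, and therefore so is $\jj\otimes\OO_X(K+4H)$. The ideal $\jj$ is trivial on $X_{\rm reg}$. For a crepant valuation we have $v(\jj)\geq1$, because a resolution is not an immersion along an exceptional divisor.

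Every section of $\jj$ thus vanishes on $\Sigma$. For curves in $\Sigma$ we use the following substitute.

\begin{lemma}\label{G}
For every irreducible curve $\Gamma\subseteq\Sigma$ there is a section $G$ of bounded degree, not identically zero on $\Gamma$, such that
$$v(G)\geq \tfrac17\,v(I_\Gamma)-1$$
for every crepant valuation $v$.
\end{lemma}

\begin{proof}
Let $\eta$ be the generic point of $\Gamma$, and let $c$ be the log canonical threshold of $\jj$ at $\eta$. There is a crepant valuation centered at $\eta$, so $c\leq1$. Put $\mathfrak b=\mathcal J(\jj^c)$. Since $\jj_\eta$ is $\mm_\eta$-primary and $c$ is the threshold, we have $\mathfrak b_\eta=\mm_\eta$. In particular $\mathfrak b\subseteq I_\Gamma$.

The fundamental cycle of a Du Val singularity has coefficients at most $6$, so the log canonical threshold of $\mm_\eta$ is at least $1/6$. Thus $\mathcal J(\mathfrak b^{1/7})$ is trivial at $\eta$. By two applications of Lemma \ref{nadel}, this ideal is generated by sections of bounded degree. A general one has the required properties.
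\end{proof}

\subsection{Reduction to crepant divisors}
In this section we show that Theorem \ref{crepant} implies Theorem \ref{main}.

Let $S$ be the minimal resolution of a general member of $|H|$. It is a minimal surface of general type with $K_S^2=m(m+1)^2V$. Noether's inequality and Noether's formula give $\sum_i b_i(S)\lesssim V$.

Suppose that the center of a crepant valuation $v$ is a curve $\Gamma_v$. Then $E_v$ is birationally ruled over a smooth curve $W_v$, which is finite of some degree $n_v$ over $\Gamma_v$. It contributes $n_v\deg\Gamma_v$ exceptional curves to $S$. The exceptional curves are independent in $H^2(S)$, so
\begin{equation}\label{curves}
\sum_{v\text{ centered on a curve}}n_v\deg\Gamma_v\lesssim V.
\end{equation}
In particular $\deg\Sigma\lesssim V$.

\begin{proposition}\label{topology}
Let $f\colon Y\to X$ be a projective crepant resolution, and let $r$ be the number of crepant valuations centered at points. Then
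$$b_1(Y)\lesssim V,\qquad b_2(Y)\lesssim V+r,\qquad b_3(Y)\lesssim V^2+\sum_{v}q(E_v).$$
\end{proposition}

\begin{proof}
We identify $S$ with a general member of $|f^*H|$. The map $H^1(Y)\to H^1(S)$ is injective by Kawamata--Viehweg vanishing, which gives the first bound.

The morphism $f$ is semismall over $X\setminus P$. By the Decomposition Theorem \cite{BBD82}, \cite{dCM05},
$$\mathbf Rf_*\QQ_Y[3]\cong\mathcal P^{-1}[1]\oplus\mathcal P^0\oplus\mathcal P^1[-1],$$
where the $\mathcal P^i$ are perverse and $\mathcal P^1$ is supported on $P$. The stalk of $\mathcal P^1$ at $x$ is a summand of $H^4(f^{-1}(x))$. As $X\setminus f(S)$ is affine, Artin vanishing gives $\dim H^4(Y\setminus S)\leq r$. By Poincar\'e duality $\dim H^2(Y,S)\leq r$, and so $b_2(Y)\leq b_2(S)+r$.

For $b_3$ we follow Milnor's method \cite{Mil64}. Take four general sections $s_0,\dots,s_3$ of $H$, and put $z_j=s_j/s_0$. Let $J\in H^0(X,K+4H)$ be their Jacobian, and put $D=\dv(s_0J)$ and $U=X\setminus D$. The map $(z_1,z_2,z_3)$ is \'etale on $f^{-1}(U)$, so $f^{-1}(U)\cong U$.

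A basis $u_i$ of $H^0(X,\OO_X(D))$ embeds $U$ as a closed submanifold of an affine space. For general constants $c_i$, the function $\sum|u_i-c_i|^2$ is a proper Morse function on $U$. Its critical points are the solutions of
$$\sum_i(\bar u_i-\bar c_i)\frac{\partial u_i}{\partial z_j}=0,\qquad j=1,2,3,$$
and of the conjugate equations. Each $\partial u_i/\partial z_j$ is a section of $\OO_X(3D)$. So, if $\overline X$ is the conjugate variety, these six equations are sections of $\OO(3D)\boxtimes\OO(3\overline D)$ on $X\times\overline X$. Nondegenerate critical points give isolated solutions. By B\'ezout, $\sum_ib_i(U)\lesssim V^2$.

The kernel of $H^3(Y)\to H^3(U)$ is a quotient of $\bigoplus H^1(\widetilde D_i)$, where the $\widetilde D_i$ are resolutions of the components of $Y\setminus U$ \cite[Corollaire 8.2.8]{Del74}. The exceptional components contribute $2\sum q(E_v)$. If $D_i$ is a component of $D$, then $q(\widetilde D_i)$ is at most the geometric genus of a general hyperplane section of $D_i$, hence at most $(\deg D_i)^2$. The sum of these terms is $\lesssim V^2$.
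\end{proof}

\section{Main theorem}

\subsection{Outline of the proof}
Sections \ref{setup}--\ref{proof} contain the proof of Theorem \ref{crepant}. In Section \ref{setup} we choose a general projection $p$ to a plane, and attach an arc to each crepant valuation centered at a point. In Section \ref{contactsec} we bound the contact of these arcs with a curve in terms of the degree of the curve.

This bound is then applied to two curves. In Section \ref{base} we use stable reduction to show that the critical curve of $p$ follows each crepant arc closely. This controls the number of valuations induced on the plane. In Section \ref{fibers} we count the crepant divisors over one such valuation, by means of a curve cut out by two sections of $\jj$. The two estimates are multiplied in Section \ref{proof}.

\subsection{Set up}\label{setup}
Let $\KK=\bigcup_n\CC((T^{1/n}))$, with its valuation normalized by $\ord T=1$. The order of a vector is the least order of its entries.

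\subsubsection{} We make four choices, in the following order.

\begin{enumerate}[label=(\alph*)]
\item Let $J_1,J_2$ be general sections of $\jj\otimes\OO_X(K+4H)$. They cut out a complete intersection curve $Z$ with $\deg Z\lesssim V$, and $v(J_1)=v(J_2)=v(\jj)$ for all crepant $v$.

\item Let $X_0$ be the complement of a general hyperplane section, with affine coordinates $x_i$. Let $t$ be a general linear function of the $x_i$. For $x\in P$ put $t_x=t-t(x)$. For a crepant valuation $v$ centered at $x$, put
$$a_v=v(t_x)=v(\mm_x)\leq M.$$

\item For each such $v$, take a general point of the corresponding divisor on a resolution. Near this point choose analytic coordinates $(\tau,u_1,u_2)$ with $t_x=\tau^{a_v}$. Then $v=\ord_\tau$, and for each curve $\Gamma\subseteq\Sigma$ the ideal $I_\Gamma$ pulls back to a power of $(\tau)$. Let $\gamma_v\in X_0(\KK)$ be the point given by $\tau=T^{1/a_v}$ and $u_1=u_2=0$.

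\item Let $k_0\subset\CC$ be a countable algebraically closed field over which $X$ and the algebraic data above are defined, and which contains the coefficients of all the $\gamma_v$. Put $y=\sum c_ix_i$, where the $c_i\in\CC$ are algebraically independent over $k_0$. Write $y_x=y-y(x)$.
\end{enumerate}

\subsubsection{} The map $p=(t,y)\colon X_0\to\Af^2$ is a general linear projection. It is injective on $P$, and maps $\Sigma$ birationally onto its image. For a crepant $v$ centered at $x\in P$, and a generator $\omega$ of $\omega_X$ at $x$, generality gives
\begin{equation}\label{genjac}
v(\jj)=\min_i\,v\big(dt\wedge dy\wedge dx_i/\omega\big).
\end{equation}

Let $\Pi$ be the closure of the locus in $X_0\cap X_{\rm reg}$ where $dt\wedge dy=0$. By Kleiman's transversality theorem it is a curve, possibly empty. On $X_0\cap X_{\rm reg}$ it is cut out by sections of $K+4H$, so $\deg\Pi\lesssim V$ by B\'ezout. Put
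$$\Lambda=\Pi\cup\Sigma,$$
and let $\Delta\subset\PP^2$ be the reduced curve formed by the one-dimensional components of the closure of $p(\Lambda)$. Both $\Lambda$ and $\Delta$ have degree $\lesssim V$.

After blowing up its base points, $p$ becomes a projective morphism whose general fiber is a connected curve of genus at least $2$. Over $\Af^2$, this family is smooth outside $\Delta$ and a finite set.

\subsubsection{} Let $v$ be crepant with center $x\in P$, and write $a=a_v$. In the chart (c), expand $y_x=\sum_{j\geq a}b_j(u)\tau^j$. Since $dt\wedge dy\neq0$, some $b_j$ is not constant. Let $j_0$ be the first such index, and put
$$\ell=j_0/a\geq1,\qquad \varphi=\sum_{j<j_0}b_jT^{j/a}.$$

\begin{definition}
The triple $\theta_v=(a,\ell,\varphi)$ is the \emph{type} of $v$.
\end{definition}

We have $\ord(y_x(\gamma_v)-\varphi)\geq\ell$. The form $dt\wedge dy$ is divisible by $\tau^{a-1+a\ell}$, so (\ref{genjac}) gives
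\begin{equation}\label{depth}
v(\jj)\geq a\ell.
\end{equation}
If $h=\prod_j(y_x-\psi_j(t_x))$ is a monic polynomial over $\CC[[t_x]]$, with roots $\psi_j\in\KK$, then
\begin{equation}\label{gauss}
v(h)=a\sum_j\min\{\ell,\ord(\psi_j-\varphi)\},
\end{equation}
because $b_{j_0}$ is not constant. The same computation applies to any polynomial in $t$ and $y$. Hence $x$ and the type determine the restriction of $v$ to $\CC(t,y)$.

The residue field of this restriction has transcendence degree one. Let $W_v$ be the smooth projective curve whose function field is its algebraic closure in $\CC(E_v)$, and let $n_v$ be the degree of this finite extension. Let $g_v$ be the genus of a general fiber of $E_v\dashrightarrow W_v$.

\subsection{Contact with curves}\label{contactsec}
For $x\in P$, an \emph{arc at $x$} is a point $\beta\in X_0(\KK)$ with $t_x(\beta)=T$ and $\ord(\beta-x)>0$. A curve contains finitely many arcs at $x$, namely its Puiseux parametrizations with respect to $t_x$.

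\begin{definition}
For an arc $\beta$ at $x$, put
$$\kappa(\beta)=\max_v\ \min\big\{\ord(\beta-\gamma_v),\ v(\jj)/a_v\big\},$$
where $v$ runs over the crepant valuations centered at $x$. For an irreducible curve $\Gamma$, let $\kappa_x(\Gamma)$ be the sum of $\kappa(\beta)$ over the arcs at $x$ lying on $\Gamma$. We extend $\kappa_x$ linearly to cycles.
\end{definition}

\begin{proposition}\label{contact}
Let $\Gamma$ be an effective $1$-cycle on $X$, and let $\Gamma_\Sigma$ be the part of it supported on $\Sigma$. There are numbers $\varepsilon_x(\Gamma)\geq0$ such that
$$\kappa_x(\Gamma)\leq7\mult_x\Gamma_\Sigma+\varepsilon_x(\Gamma)\qquad\text{and}\qquad\sum_{x\in P}\varepsilon_x(\Gamma)\lesssim\deg\Gamma.$$
\end{proposition}

\begin{proof}
We may assume that $\Gamma$ is an irreducible curve. Let $\beta$ be an arc at $x$ on $\Gamma$, and let $v$ realize the maximum defining $\kappa=\kappa(\beta)$. For any function $g$ regular at $x$ we have $\ord g(\gamma_v)\geq v(g)/a_v$ and $\ord(g(\beta)-g(\gamma_v))\geq\kappa$. Therefore
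\begin{equation}\label{transfer}
\ord g(\beta)\geq\min\{\kappa,\ v(g)/a_v\}.
\end{equation}

Suppose that $\Gamma\not\subseteq\Sigma$. Choose a section $J$ of $\jj\otimes\OO_X(K+4H)$ that is not identically zero on $\Gamma$. Then (\ref{transfer}) gives $\ord J(\beta)\geq\kappa$. Summing over all $x$ and $\beta$, we get $\sum_x\kappa_x(\Gamma)\leq(K+4H)\cdot\Gamma$.

Suppose that $\Gamma\subseteq\Sigma$, and take $G$ as in Lemma \ref{G}. The ideal $I_\Gamma$ vanishes on $\beta$, so it has order at least $\kappa$ on $\gamma_v$. By the choice (c), this means that $v(I_\Gamma)\geq a_v\kappa$. Now (\ref{transfer}) gives $\ord G(\beta)\geq\kappa/7-1$. Since $t$ is general, $\Gamma$ contains exactly $\mult_x\Gamma$ arcs at $x$. So we can take $\varepsilon_x(\Gamma)=7(\dv G\cdot\Gamma)_x$.
\end{proof}

Next we show that projecting does not increase contact. This needs an argument for $\Pi$, which moves with $p$. Differentiating with respect to the projection is a standard device in the theory of polar curves; compare \cite{Tei77}.

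\begin{lemma}\label{envelope}
Let $v$ be crepant with center $x\in P$. Let $\beta\in X_0(\KK)$ be a point of $Z\cup\Lambda$ with $t_x(\beta)=T$. Then
$$\ord\big(y(\beta)-y(\gamma_v)\big)=\ord(\beta-\gamma_v).$$
\end{lemma}

\begin{proof}
The inequality $\geq$ is clear. Choose derivations $\partial_i$ of $\CC$ over $k_0$ with $\partial_ic_j=\delta_{ij}$, and let them act on $\KK$ coefficientwise. They kill $\gamma_v$, and they do not decrease orders. The vector $\partial_i\beta$ is tangent to $X$ at $\beta$, and $dt(\partial_i\beta)=0$.

If $\beta$ lies on a component of $Z\cup\Sigma$, then $\partial_i\beta$ is tangent to that component, since the component is defined over $k_0$. As $dt$ is nonzero on its tangent line at $\beta$, we get $\partial_i\beta=0$. If $\beta$ lies on $\Pi$, then $X$ is smooth at $\beta$, and $dt\neq0$ there by generic smoothness. So $dy$ is a multiple of $dt$ at $\beta$. In both cases $dy(\partial_i\beta)=0$, and hence
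$$\partial_i\big(y(\beta)-y(\gamma_v)\big)=x_i(\beta)-x_i(\gamma_v).$$
This holds for all $i$, and gives the other inequality.
\end{proof}

\subsection{Valuations on the plane}\label{base}
In this section we count the types. The tool is the following lemma.

\begin{lemma}\label{stable}
Let $B\to\Af^2$ be a dominant morphism from a smooth surface, and let $\sigma,s$ be regular parameters at a point $b\in B$. Assume that near $b$ the pullback of the family $p$ is smooth over $\{\sigma\neq0\}$. Let $L$ be the field $\CC(X)\otimes_{\CC(t,y)}\CC(B)$.
\begin{enumerate}[label=\rm(\roman*)]
\item If an extension $\tilde v$ to $L$ of a crepant valuation has center $b$ on $B$, then $\tilde v(s)<1$.
\item Let $F$ be a prime divisor of $L$ that dominates the curve $\{\sigma=0\}$ and satisfies $A_\Omega(\ord_F)=1$. Then the normalization of this curve in $\CC(F)$ is unramified over $b$.
\end{enumerate}
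\end{lemma}

\begin{proof}
Shrink $B$, and adjoin $\sigma'=\sigma^{1/n}$ with $n$ sufficiently divisible. The family then has stable reduction at the generic point of $\{\sigma'=0\}$. By Theorem \ref{djo} it extends to a stable family $\mathcal C$. Locally in the analytic topology, $\mathcal C$ is either smooth over the base or of the form $uu'=\sigma'^k$. So $\mathcal C$ is normal and Gorenstein, and $(\mathcal C,\dv(\sigma's))$ is log canonical. Extending $\tilde v$ further and using (\ref{logorder}), we obtain
$$1=A_\Omega(\tilde v)\geq A_{\mathcal C}(\tilde v)\geq\tilde v(\sigma')+\tilde v(s)>\tilde v(s).$$
This proves (i).

The group $\mu_n$ acts on $\mathcal C$, and the quotient has function field $L$. By the local description, near each point of $\mathcal C$ over $b$ there is a vector field $\xi$ with $\xi(s)=1$ and $\xi(\sigma')=0$. After averaging, $\xi$ is invariant under the stabilizer of the point. Its flow shows that $\mathcal C/\mu_n$, together with the function $\sigma$, is locally a product with the $s$-disc.

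The same is then true of the functorial resolution $\mathcal Y$ of $\mathcal C/\mu_n$ (see \cite[Chapter 3]{Kol07}). By (\ref{logorder}), $F$ is a divisor on $\mathcal Y$. It is a component of $\{\sigma=0\}$, so its normalization is smooth and proper over the $s$-disc. The Stein factorization is therefore \'etale over $b$.
\end{proof}

Fix $x\in P$. By a \emph{root} of $\Delta$ we mean a series $\psi\in\KK$ of positive order such that $(t_x,y_x)=(T,\psi)$ lies on $\Delta$. Near $p(x)$, and away from $\{t_x=0\}$, the curve $\Delta$ is defined by $\prod_\psi(y_x-\psi(t_x))$. For a type $\theta=(a,\ell,\varphi)$, let $N(\theta)$ be the number of roots with $\ord(\psi-\varphi)\geq\ell$.

\begin{proposition}\label{types}
For every $x\in P$, the point $p(x)$ is a singular point of $\Delta$. Moreover
$$\sum_\theta\big(1+N(\theta)\big)\lesssim1+\kappa_x(\Lambda),$$
where $\theta$ runs over the distinct types of crepant valuations centered at $x$.
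\end{proposition}

\begin{proof}
Let $v$ be crepant with center $x$. If $\Delta$ were smooth or empty near $p(x)$, then Lemma \ref{stable}(i) would apply with $B=\Af^2$ and $b=p(x)$. This is impossible, since $v(s)\geq1$.

Let $\theta_v=(a,\ell,\varphi)$, and put $\rho=\ell-1/a\geq0$. We claim that some root satisfies $\ord(\psi-\varphi)>\rho$. Consider the map from the $(\sigma,s)$-plane given by
$$t_x=\sigma^a,\qquad y_x=\varphi+\sigma^{a\rho}s,$$
where $T^{1/a}=\sigma$ in $\varphi$. If the claim fails, then every factor $y_x-\psi$ becomes a fractional power of $\sigma$ times a unit near the origin. So the preimage of $\Delta$ is contained in $\{\sigma=0\}$ there. On the other hand, setting $\sigma=\tau$ in the chart (c) defines an extension $\tilde v$ of $v$ with $\tilde v(\sigma)=\tilde v(s)=1$. This contradicts Lemma \ref{stable}(i), and the claim follows.

Every root $\psi$ lifts to a point $\beta\in X_0(\KK)$ on $\Lambda$ with $t_x(\beta)=T$ and $y_x(\beta)=\psi$. By Lemma \ref{envelope} and (\ref{depth}), $\beta$ is an arc at $x$, and
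\begin{equation}\label{lift}
\kappa(\beta)\geq\min\{\ell,\ord(\psi-\varphi)\}.
\end{equation}

Take $\psi$ as in the claim. Then $\kappa(\beta)>\rho$. All exponents of $\varphi$ are at most $\rho$, so $\varphi$ is the truncation of $y_x(\beta)$ at $\rho$. Thus the type is determined by $\beta$, $a$ and $\rho$. If $\rho=0$, the type is $(1,1,0)$. For fixed $\beta$ and $a\leq M$, there are at most $a\kappa(\beta)$ positive values of $\rho\in\frac1a\ZZ$. Hence there are at most $1+M^2\kappa_x(\Lambda)$ types.

Similarly, if $\psi$ is counted by $N(\theta)$, then (\ref{lift}) gives $\kappa(\beta)\geq\ell$, and $\theta$ is determined by $\beta$, $a$ and $\ell$. Hence $\sum_\theta N(\theta)\leq M^2\kappa_x(\Lambda)$.
\end{proof}

\subsection{Crepant divisors of a given type}\label{fibers}
In this section we prove the second estimate. The way Step 2 isolates chains of $(-2)$-curves goes back to Artin and Winters \cite{AW71}.

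\begin{proposition}\label{fiber}
For every $x\in P$ and every type $\theta$,
$$\sum_v(n_v+g_v)\lesssim\kappa_x(Z),$$
where $v$ runs over the crepant valuations with center $x$ and type $\theta$.
\end{proposition}

\begin{proof}
Put $\mu=\mult_xX$. The cycle $Z$ has $\mult_xZ\geq\mu$ arcs at $x$, counted with multiplicity. Each has $\kappa\geq1$, by (\ref{depth}) and the generality of $t$. Hence
\begin{equation}\label{mu}
\mu\leq\kappa_x(Z).
\end{equation}

\emph{Step 1: a surface singularity.}
The valuations in question restrict to a multiple of one normalized discrete valuation $w$ of $\CC(t,y)$. Let $R$ be the strict henselization of its valuation ring, with uniformizer $\pi$ and residue field $k$. Let $\mathcal S$ be the localization of $X_0\times_{\Af^2}\Spec R$ at the point over $x$.

The map $p$ is flat at $x$, and its fiber is a reduced curve germ $C_x$, a general curve section through $x$. So $\mathcal S$ is a normal Gorenstein surface germ with special fiber $C_x\otimes k$. Let $\widetilde{\mathcal S}$ be its minimal resolution, with exceptional curves $E_i$. Write
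$$\dv\pi=C'+\sum e_iE_i,$$
where $C'$ is the strict transform of the special fiber.

Let $\omega$ generate $\omega_X$ at $x$. Its divisor on $\widetilde{\mathcal S}$ is a canonical divisor, and is effective because $X$ is canonical. It contains $C'$, because the components of $C'$ are exceptional over $X$ and their centers meet $X_{\rm reg}$.

Call $E_i$ \emph{crepant} if it does not appear in $\dv\omega$. Such a curve induces a crepant valuation $v_i$ centered at $x$, and $e_i\leq v_i(t_x)\leq M$. Conversely, $\omega$ vanishes along every divisor that is exceptional over $\widetilde{\mathcal S}$. So each $v$ in the statement splits into $n_v$ crepant curves on $\widetilde{\mathcal S}$, of geometric genus $g_v$.

\emph{Step 2: reduction to chains.}
Put $k_i=K_{\widetilde{\mathcal S}}\cdot E_i\geq0$. We claim that
\begin{equation}\label{kdegree}
\sum e_ik_i\leq2\delta(C_x)\leq2\mu.
\end{equation}
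Recall that $2\delta(C_x)$ is the total pole order, on the normalization, of a generator of $\omega_{C_x}$.

For the first inequality write $K_{\widetilde{\mathcal S}/\mathcal S}=-D$. Then $\sum e_ik_i=D\cdot C'$. By adjunction, the pole order is $(D+\sum e_iE_i)\cdot C'+2\delta(C')$, which is at least $D\cdot C'$.

For the second, take a resolution $X'\to X$ with $\mm_x\OO_{X'}=\OO_{X'}(-F)$. The normalization $\widetilde C$ of $C_x$ is the intersection of the strict transforms of $\dv t_x$ and $\dv y_x$. By adjunction, the pole order is $(2F-K_{X'/X})\cdot\widetilde C\leq2F\cdot\widetilde C=2\mu$.

The curves with $k_i=0$ are smooth rational $(-2)$-curves. The others satisfy $p_a(E_i)\leq k_i$ and $-E_i^2\leq3k_i$. By (\ref{kdegree}), there are at most $2\mu$ curves of the second kind, and $\sum g_v\leq2\mu$. As $\dv\pi\cdot E_i=0$, a curve of the second kind meets at most $-e_iE_i^2\leq3e_ik_i$ other exceptional curves.

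A crepant $(-2)$-curve is disjoint from $\dv\omega$. So it misses $C'$, and all exceptional curves meeting it are crepant. Hence the crepant $(-2)$-curves make up entire connected components $\Theta$ of the union of the $(-2)$-curves. The exceptional fiber is connected and meets $C'$, so each $\Theta$ meets a curve with $k_i>0$. Thus there are at most $6\mu$ components $\Theta$.

Each $\Theta$ is an ADE configuration, and becomes a chain after removing at most one curve. By (\ref{mu}), it remains to bound the number of edges in these chains.

\emph{Step 3: the order of $\jj$ varies along a chain.}
For a crepant curve put $z_i=v_i(\jj)$. Let $g$ be a general linear function of the affine coordinates, and put $J=dt\wedge dy\wedge dg/\omega$. By (\ref{genjac}), $\ord_{E_i}J=z_i$.

The divisors of $\pi$ and $J$ are effective and have degree zero on each $E_i$. So the sequences $e_i$ and $z_i$ are concave along each chain. Since $1\leq e_i\leq M$, at most $2M$ edges of a chain have $e_i\neq e_{i+1}$.

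We claim that at most one edge has both $e_i=e_{i+1}$ and $z_i=z_{i+1}$. Otherwise, by concavity, both sequences are constant on three consecutive curves $E_{i-1},E_i,E_{i+1}$. Then no other component of $\dv\pi$ or $\dv J$ meets $E_i$. Identify $\widehat R$ with $k[[\pi]]$. At the point $E_i\cap E_{i+1}$ there are formal coordinates $u,u'$ over $k$ with
$$\pi=(uu')^{e_i},\qquad J=(\text{unit})\cdot(uu')^{z_i}.$$
As relative forms over $R$, we have $dg=J\cdot\omega/(dt\wedge dy)$. At this point $\omega/(dt\wedge dy)$ is a power of $\pi$ times a generator of the relative dualizing sheaf. Therefore
$$d\pi\wedge dg=(\text{unit})\cdot(uu')^n\,\frac{du}u\wedge\frac{du'}{u'}$$
for some integer $n$. On the other hand, if $g=\sum g_{jl}u^ju'^l$, then
$$d\pi\wedge dg=e_i(uu')^{e_i}\sum(l-j)\,g_{jl}\,u^ju'^l\;\frac{du}u\wedge\frac{du'}{u'}.$$
No power of $uu'$ occurs in the last series. This contradiction proves the claim.

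Call an edge \emph{good} if $e_i=e_{i+1}$ and $z_i\neq z_{i+1}$. We have shown that all but $2M+1$ edges of each chain are good.

\emph{Step 4: counting good edges.}
The ideal $\mathfrak a=(J_1,J_2)\OO_{\mathcal S}$ is primary to the maximal ideal. Put $z_i=\ord_{E_i}\mathfrak a$ for every exceptional curve; on crepant curves this agrees with the previous definition. Let $F=\sum z_iE_i$. Intersecting two general generators of $\mathfrak a$ gives $\length(\OO_{\mathcal S}/\mathfrak a)\geq-F^2$. The relations $\dv\pi\cdot E_i=0$ give
$$-F^2=\sum_{i<j}e_ie_j(E_i\cdot E_j)\Big(\frac{z_i}{e_i}-\frac{z_j}{e_j}\Big)^2+\sum_i\frac{z_i^2}{e_i}(C'\cdot E_i).$$
Each good edge contributes at least $1$. So the number of good edges is at most $\length(\OO_{\mathcal S}/\mathfrak a)$.

The ring $\widehat\OO_{Z,x}$ is a finite Cohen--Macaulay module of dimension one over $\CC[[t_x,y_x]]$. It therefore has a square presentation matrix. Up to a unit, the determinant is
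$$h=\prod_\beta\big(y_x-y_x(\beta)\big),$$
where $\beta$ runs over the arcs of $Z$ at $x$, with multiplicities. Tensoring the presentation with $\widehat R$ gives $\length(\OO_{\mathcal S}/\mathfrak a)=w(h)$.

Finally, let $v$ have type $\theta=(a,\ell,\varphi)$. By (\ref{gauss}), Lemma \ref{envelope} and (\ref{depth}),
$$w(h)\leq v(h)=a\sum_\beta\min\{\ell,\ord(\beta-\gamma_v)\}\leq M\kappa_x(Z).$$
This completes the proof.
\end{proof}

\subsection{Proof}\label{proof}
We now put the estimates together.

\begin{proof}[Proof of Theorem \ref{crepant}]
Let $\Delta'$ be a general polar curve of $\Delta$. It has degree $\deg\Delta-1$, and no component in common with $\Delta$ or $p(Z)$. At a point of multiplicity $\nu\geq2$ on $\Delta$, it has multiplicity at least $\nu-1\geq\nu/2$.

\emph{Divisors centered on curves.}
Their number is $\lesssim V$ by (\ref{curves}). Let $v$ be one of them, and let $\widetilde\Gamma_v$ be the normalization of its center. Apply Lemma \ref{stable}(ii) with $B=\Af^2$. It shows that $W_v\to\widetilde\Gamma_v$ can ramify only over $\Sing\Delta$ and the line at infinity.

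Intersecting $p(\Gamma_v)$ with $\Delta'$ and with that line, we find at most $\deg\Gamma_v\cdot\deg\Delta$ branch points. The genus of $\widetilde\Gamma_v$ is at most $(\deg\Gamma_v)^2$. By the Hurwitz formula,
$$q(E_v)=g(W_v)\lesssim V\,n_v\deg\Gamma_v.$$
The sum of these numbers is $\lesssim V^2$, again by (\ref{curves}).

\emph{Divisors centered at points.}
Let $v$ have center $x\in P$ and type $\theta=(a,\ell,\varphi)$. We first bound the genus of $W_v$. Consider the map from the $(\sigma,s)$-plane given by
$$t_x=\sigma^a,\qquad y_x=\varphi+\sigma^{a\ell}s.$$
Setting $\sigma=\tau$ defines an unramified extension $\ord_F$ of $v$ to $\CC(X)(\sigma)$. We have $A_\Omega(\ord_F)=1$, and $F$ dominates the line $\{\sigma=0\}$.

Let $W'\to\PP^1$ be the normalization of the projective $s$-line in $\CC(F)$. The curve $W'$ dominates $W_v$. Since $[\CC(F):\CC(E_v)]\leq a$, the degree of $W'\to\PP^1$ is at most $an_v$.

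Near a point $(0,s_0)$, the preimage of $\Delta$ is contained in $\{\sigma=0\}$, unless $s_0$ is the coefficient of $T^\ell$ in one of the roots counted by $N(\theta)$. By Lemma \ref{stable}(ii), $W'\to\PP^1$ has at most $1+N(\theta)$ branch points. Therefore
$$1+q(E_v)\leq1+g(W_v)+g_v\lesssim(n_v+g_v)\big(1+N(\theta)\big).$$
Propositions \ref{types} and \ref{fiber} now give
\begin{equation}\label{product}
\sum_{v\text{ centered at }x}\big(1+q(E_v)\big)\lesssim\big(1+\kappa_x(\Lambda)\big)\,\kappa_x(Z).
\end{equation}

It remains to sum over $x$. Put $\nu_x=\mult_{p(x)}\Delta$. We have $\nu_x\geq2$ by Proposition \ref{types}, and $\nu_x\geq\mult_x\Sigma$ because $p$ is birational on $\Sigma$. By Proposition \ref{contact}, the right-hand side of (\ref{product}) is
$$\lesssim\big(\nu_x+\varepsilon_x(\Lambda)\big)\big(\mult_xZ+\varepsilon_x(Z)\big).$$
Both $\nu_x$ and $\mult_xZ$ are $\lesssim V$, and so are the sums $\sum_x\varepsilon_x(\Lambda)$ and $\sum_x\varepsilon_x(Z)$. So the three terms involving some $\varepsilon_x$ have sum $\lesssim V^2$. For the last term, recall that $p$ is injective on $P$. B\'ezout's theorem in the plane gives
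$$\sum_{x\in P}\nu_x\mult_xZ\leq2\,(\Delta'\cdot p_*Z)\lesssim V^2.$$
This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the base point free theorem, $Y$ is a projective crepant resolution of its canonical model $X$. The threefold $X$ has Gorenstein canonical singularities, and $K_X^3=K_Y^3$. The result follows from Proposition \ref{topology}, Theorem \ref{crepant} and Poincar\'e duality.
\end{proof}

\subsection{Sharpness}
In this section we check that the exponent in Theorems \ref{main} and \ref{crepant} is optimal. We use small resolutions of fiber products, as Schoen did for elliptic surfaces \cite{Sch88}.

\begin{example}\label{example}
Take Lefschetz pencils of plane quartics $f_0+\lambda f_1$ and $f_0'+\lambda f_1'$. Each has $27$ singular members, all irreducible with one node. Choose the parameters so that both pencils are smooth at $\lambda=\infty$, and $\lambda=0$ is the only value at which both are singular. For $N\geq2$, let
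$$X_N=\big\{\lambda_0^Nf_0+\lambda_1^Nf_1=\lambda_0^Nf_0'+\lambda_1^Nf_1'=0\big\}\subset\PP^1\times\PP^2\times\PP^2.$$
Its dualizing sheaf $\OO(2N-2,1,1)$ is ample, of degree $216N-192$.

The threefold $X_N$ is the fiber product over $\PP^1$ of two surfaces, each with one singular point, of type $A_{N-1}$. Let $S_N$ and $S_N'$ be their minimal resolutions. In each of them, the fiber over $0$ is a cycle of $N$ smooth curves, and there are $26N$ other singular fibers, each with one node.

The singularities of $S_N\times_{\PP^1}S_N'$ are $N^2$ ordinary double points, at the pairs of nodes over $0$. Blowing up the $N^2$ components of the fiber over $0$, one after another, gives a projective small resolution $Y_N$. The morphism $Y_N\to X_N$ is crepant, so $K_{Y_N}$ is nef and big, with $K_{Y_N}^3=216N-192$. The components of the fiber over $0$ are numerically independent, so $\rho(Y_N)\geq N^2$. All but one of them are exceptional over $X_N$.

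A fiber of $S_N$ or $S_N'$ with $\delta$ nodes has Euler number $\delta-4$, and the small resolution adds $1$ for each double point. Summing over the fibers, we obtain
$$c_3(Y_N)=2\cdot16-4\,(27N+27N)+N^2+N^2=2N^2-216N+32.$$
\end{example}

\begin{proof}[Proof of Corollary \ref{cor}]
The upper bounds follow from Theorem \ref{main}. For the lower bounds, take $Y_N$ with $N=\lfloor V/216\rfloor$.
\end{proof}

\end{document}
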